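\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\PP{\mathbf P}\def\EE{\mathbf E}\def\cW{\mathcal W}\def\cC{\mathcal C}
\def\d{\mathrm d}\def\e{\mathrm e}\def\vv{\varepsilon}\def\nn{\nabla}\def\bm{\bar\mu_t}
\allowdisplaybreaks

\title{\bf Exact Wasserstein Asymptotics for Empirical Measures of Subordinated Diffusions on Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu_t^B$ be the empirical measure of a subordinated diffusion with invariant measure $\mu=\e^V\d x$ on a compact $d$-dimensional manifold $M$, whose boundary need not be convex. We find the renormalized limit of $\W_p(\mu_t^B,\mu)$ for every $p\ge1$ and every $d$. For the Bernstein function $B(\lambda)=\lambda^\alpha$, uniformly in the starting point,
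$$\E^x[\W_p(\mu_t^B,\mu)^p]\sim\begin{cases}
t^{-p/2}\,\E\|\Xi\|_{-1,p}^p,& d<2(1+\alpha),\\
C_{d,p}\,(t^{-1}\log t)^{p/2}\int_M\e^{(1-\frac p2)V}\d x,& d=2(1+\alpha),\\
c_{d,\alpha,p}\,t^{-\frac p{d-2\alpha}}\int_M\e^{(1-\frac p{d-2\alpha})V}\d x,& d>2(1+\alpha),
\end{cases}$$
where $\Xi$ is a Gaussian field and the constants are given by variational formulas. In the last two cases the renormalized cost itself converges in every $L^q$. For $\alpha=1$ this proves conjectures of Trevisan--Wang--Zhu and Mariani--Trevisan. As a by-product, the two thermodynamic constants of the Poisson matching problem agree for all $p\ge1$ and $d\ge3$.
\end{abstract}

\section{Introduction}

The Wasserstein convergence of empirical measures of diffusions on compact manifolds was described in \cite{WZ}, and Wang and Wu \cite{WW} carried the analysis over to subordinated diffusions. For a generator of order $2\alpha$ they found three regimes, according to the sign of $d-2(1+\alpha)$. They identified the limit of $t\E[\W_2^2]$ in low dimensions when the boundary is empty or convex, and estimated the order of convergence in the other two regimes. We prove that the renormalized limit exists in all three regimes, for every $\W_p$ with $p\ge1$ and for any smooth boundary.

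Throughout, $M$ is a compact connected Riemannian manifold of dimension $d$, with distance $\rho$ and with a smooth, possibly empty, boundary. We fix a probability measure $\mu=\e^V\d x$ with $V\in C^2(M)$, and a $C^1$ vector field $Z$ with $\mu(Zf)=0$ for all $f\in C^1(M)$. The setting of \cite{WW} is $Z=0$. Put $L=\Delta+\nn V$. Let $X_t$ be the reflecting diffusion generated by $L+Z$, with semigroup $P_t$ and heat kernel $p_t$ relative to $\mu$. The positive Neumann eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of $-L$ satisfy $\lambda_i\asymp i^{2/d}$. We denote the normalized eigenfunctions by $\phi_i$.

Let $\mathbf B$ be the class of Bernstein functions $B\not\equiv0$ with $B(0)=0$. For $\alpha\in[0,1]$ and $b>0$ put
$$\mathbf B(\alpha,b):=\Big\{B\in\mathbf B:\ \lim_{\lambda\to\infty}\lambda^{-\alpha}B(\lambda)=b\Big\}.$$
Given a subordinator $S^B$ independent of $X$ with $\E\e^{-\lambda S_t^B}=\e^{-tB(\lambda)}$, set $X_t^B=X_{S_t^B}$. Its semigroup is $P_t^B$, and
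$$\mu_t^B:=\frac1t\int_0^t\delta_{X_u^B}\,\d u,\qquad G:=\int_0^\infty(P_u^B-\mu)\,\d u,$$
where $\mu$ also stands for the operator $f\mapsto\mu(f)$. For $p\in[1,\infty)$, $\W_p^p$ is the optimal transport cost for $\rho^p$ between two measures of equal mass. We write $p'$ for the conjugate exponent, $\|\cdot\|_p$ for the norm of $L^p(\mu)$, and
$$\|\nu\|_{-1,p}:=\sup\{\nu(\phi):\ \phi\text{ Lipschitz},\ \|\nn\phi\|_{p'}\le1\}.$$

\begin{thm}[Subcritical case]\label{T1}
Let $B\in\mathbf B$ satisfy $\sum_i\frac1{\lambda_iB(\lambda_i)}<\infty$; for $B\in\mathbf B(\alpha,b)$ this means $d<2(1+\alpha)$. The centered Gaussian field $\Xi$ with $\E[\Xi(\phi)^2]=2\mu(\phi G\phi)$ has a version with $\|\Xi\|_{-1,p}<\infty$ for all $p\ge1$, and for arbitrary starting points $x_t$,
$$\sqrt t\,\W_p(\mu_t^B,\mu)\to\|\Xi\|_{-1,p}\quad\text{in law and with all moments.}$$
If $Z=0$, then $\|\Xi\|_{-1,2}^2=\sum_i\frac{2\xi_i^2}{\lambda_iB(\lambda_i)}$ with independent standard normal $\xi_i$.
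\end{thm}

To define the critical constant, let $\mathbb H$ be the space of odd functions in $L^2(\mathbb S^{d-1})$, for the uniform probability measure. Let $(\cW_\tau)_{\tau\in[0,1]}$ be a cylindrical Brownian motion on $\mathbb H$, with its natural filtration, and let $J:=\cW_1(\theta)\in\R^d$, where $\theta$ is the identity map of the sphere. Let $\mathcal D$ be the set of integrals $\int_0^1v_\tau\,\d\cW_\tau$ with $v$ predictable, bounded in $\mathbb H^d$, and such that $v_\tau(\theta)\cdot\theta=0$. Put
$$\gamma_{d,p}:=\inf_{D\in\mathcal D}\E|J+D|^p,\qquad w_d:=(2\pi)^{-d}|\mathbb S^{d-1}|.$$
Since $J$ is orthogonal to $\mathcal D$ in $L^2$, we have $\gamma_{d,2}=1$.

\begin{thm}[Critical case]\label{T2}
Let $B\in\mathbf B(\alpha,b)$ and $d=2(1+\alpha)$. For all $p,q\ge1$ we have $\gamma_{d,p}\in(0,\infty)$ and
$$\lim_{t\to\infty}\sup_{x\in M}\E^x\bigg|\Big(\frac{bt}{\log t}\Big)^{\frac p2}\W_p(\mu_t^B,\mu)^p-\gamma_{d,p}\,w_d^{p/2}\int_M\e^{(1-\frac p2)V}\d x\bigg|^q=0.$$
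\end{thm}

Finally let $d>2(1+\alpha)$, and let $G_\alpha=(-\Delta)^{-\alpha}$ on $\R^d$, with $G_0$ the identity. Let $\PP$ be the law of the random measure $\omega$ on $\R^d$ such that, for $h\in C_c(\R^d)$, the $m$-th cumulant of $\omega(h)$ is
\begin{equation}\label{CUM}
m!\int_{\R^d}(hG_\alpha)^{m-1}h\,\d z,\qquad m\ge1.
\end{equation}
Its existence is part of Lemma \ref{L61}. For $\alpha=1$ it is the occupation measure of Brownian interlacements \cite{Sz}. Write $\Theta_z\omega=\omega(\cdot+z)$. The Palm law $\PP^0$ is defined by
\begin{equation}\label{PALM}
\EE\int F(\Theta_z\omega,z)\,\omega(\d z)=\int\EE^0F(\omega,z)\,\d z,\qquad F\ge0.
\end{equation}
A \emph{shift coupling} is a random pair $(\omega,\zeta)$, $\zeta\in\R^d$, with $\omega\sim\PP$ and $\Theta_\zeta\omega\sim\PP^0$. Put
$$c_{d,\alpha,p}:=\inf\{\E|\zeta|^p:\ (\omega,\zeta)\text{ is a shift coupling}\}.$$

\begin{thm}[Supercritical case]\label{T3}
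Let $B\in\mathbf B(\alpha,b)$ and $d>2(1+\alpha)$. For all $p,q\ge1$ we have $c_{d,\alpha,p}\in(0,\infty)$ and
$$\lim_{t\to\infty}\sup_{x\in M}\E^x\bigg|(bt)^{\frac p{d-2\alpha}}\W_p(\mu_t^B,\mu)^p-c_{d,\alpha,p}\int_M\e^{(1-\frac p{d-2\alpha})V}\d x\bigg|^q=0.$$
\end{thm}

The orders of convergence were studied in \cite{WW,W,WWZ,SW}; in particular \cite{SW} gives them for all $p$ when $B(\lambda)=\lambda^\alpha$ and $Z=0$. For $p=2$ and an empty or convex boundary, the limit in Theorem \ref{T1} is in \cite{WZ,WW,W}. For other boundaries \cite{WW,W} lose a constant factor. For $p=2$, the limit of the mean in Theorem \ref{T2} is due to Trevisan, Wang and Zhu \cite{TWZ} when $(\alpha,d)=(1,4)$ and $M$ is closed, and to Schilling and Wu \cite{SW} when $(\alpha,d)=(\frac12,3)$ and $Z=0$. In the range of Theorem \ref{T3} we know of no earlier limit for any $p\ge1$. There, Mariani and Trevisan \cite{MT} proved an upper bound for Brownian motion on the flat torus, and conjectured that it is sharp and has an analogue on weighted manifolds. Theorem \ref{T3} confirms this for compact manifolds and $p\ge1$. Taking $B(\lambda)=\lambda$, the three theorems prove the conjecture of \cite{TWZ} that the renormalized limit exists for all $d$ and $p\ge1$.

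Unlike \cite{TWZ,SW}, we give no rate of convergence to the limit, and we do not treat $p<1$. The condition $B\in\mathbf B(\alpha,b)$ is stronger than the two-sided bounds on $B$ under which \cite{WW} estimates the orders.

Several ideas are borrowed. Smoothing and linearization come from \cite{AST,Le,WZ}. The martingale problem defining $\gamma_{d,p}$, its dual, and the use of gradient truncation at $p=1$ were introduced by Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT} for i.i.d.\ points on the flat two-dimensional torus. We adapt them to Markov paths on manifolds, using local kernels in place of Fourier series and Wiener chaos. The upper bound in Theorem \ref{T3} follows the localization scheme of \cite{GT,MT}. The link between shift couplings and invariant transports is from \cite{LT}, and the mean cost of an invariant transport is from \cite{HS}. Huesmann and Wachtel \cite{HW} showed that this mean cost is the limiting cost on large cubes when mass may be exchanged with the boundary. They left open, for general $p$, whether the same holds when no exchange is allowed. Proposition \ref{P62} supplies this step, and Corollary \ref{C63} answers their question for the Poisson process.

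Section 2 treats moments and modified empirical measures, and Section 3 collects some lemmas. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 4, 5 and 6.

\section{Modified empirical measures}

Replacing $t$ by $bt$, we assume $b=1$. To obtain uniformity in the starting point, we fix an arbitrary sequence $t\to\infty$ and starting points $x_t$, which may be assumed to converge to some $x_\infty$. We write $\P=\P^{x_t}$, $\|\cdot\|_{L^q}$ for the norm of $L^q(\P)$, and $\|\cdot\|_\infty$ for the supremum norm. Put $\bm=\mu_t^B-\mu$ and $\beta=d-2\alpha$. Constants $C$ may depend on $p$ and $q$, but not on $t$ or $x_t$.

Fix an open subset $O$ of the interior of $M$, of full measure, carrying a smooth orthonormal frame $E_1,\dots,E_d$. The frame identifies $T_yM$ with $\R^d$. Put $\Phi_y(z)=\exp_y(z)$. By Taylor's formula, for nearby points and locally uniformly in $O$,
\begin{equation}\label{CH}
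\begin{split}
\Phi_x^{-1}(w)&=\Phi_y^{-1}(w)-\Phi_y^{-1}(x)+O\big(\rho(x,y)^2+\rho(y,w)^2\big),\\
E_i\big[y\mapsto\Phi_y^{-1}(w)\big]&=-e_i+O(\rho(y,w)).
\end{split}
\end{equation}
For $h\in C_c(\R^d)$ and small $r$, let $h_{y,r}=r^{-d}h(\Phi_y^{-1}(\cdot)/r)$, extended by zero.

We use the following classical consequences of the parametrix construction (see e.g.\ \cite{GM}) and of the spectral gap. None of them requires convexity:
\begin{align}
p_s(x,y)+\sqrt s\,|\nn_yp_s(x,y)|&\le Cs^{-d/2}\e^{-\rho(x,y)^2/(Cs)},\qquad s\le1,\label{H1}\\
|p_s(x,y)-1|+|\nn_yp_s(x,y)|&\le C\e^{-\lambda_1s},\qquad s\ge1,\label{H2}\\
\lim_{r\to0}r^dp_{r^2s}(\Phi_y(rz),\Phi_y(rz'))&=\e^{-V(y)}\mathsf g_s(z-z'),\qquad y\in O.\label{H3}
\end{align}
Here $\mathsf g_s$ is the kernel of $\e^{s\Delta}$ on $\R^d$, and \eqref{H3} holds locally uniformly in $s>0,z,z'$, together with the first derivatives in $z'$.

\subsection{Moments}

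Let $A_s=P_s+P_s^*+2\mu$ for $s\le1$ and $A_s=C\e^{-\lambda_1s}\mu$ for $s>1$. These operators are symmetric and preserve positivity, and $|(P_s-\mu)h|\le A_s|h|$. Define
$$\bar G:=\int_0^\infty(1+u)\,\E[A_{S_u^B}]\,\d u,\qquad \kappa(r):=\sum_{i\ge1}\frac{\e^{-\lambda_ir^2}}{B(\lambda_i)},\qquad \|h\|_{(r)}:=\|h\|_1\vee r^d\|h\|_\infty.$$
By \eqref{H1} and $\lambda_i\asymp i^{2/d}$, we have $\|A_s|h|\|_\infty\le C\|h\|_{(r)}\sum_i\e^{-\lambda_i(r^2+s)}$ for $r\le1$ and $s\ge0$. Integrating in $s$, and then using the symmetry of $\bar G$, gives
\begin{equation}\label{GB}
\|\bar G|h|\|_\infty\le C\kappa(r)\|h\|_{(r)},\qquad \mu(|h|\bar G|h'|)\le C\kappa(r\vee r')\|h\|_{(r)}\|h'\|_{(r')}
\end{equation}
for $r,r'\in(0,1]$. Note that $\int_0^\infty2r\kappa(r)\d r=\sum_i\frac1{\lambda_iB(\lambda_i)}$. If $B\in\mathbf B(\alpha,1)$ and $\beta>0$, then $\kappa(r)\le Cr^{-\beta}$.

\begin{lem}\label{L21}
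For bounded $W$ let $I_t(W)=\int_0^tW(X_u^B)\d u$, $K=\|\bar G|W|\|_\infty$ and $\mathcal V=\mu(|W|\bar G|W|)$.
\begin{enumerate}
\item[(1)] If $\mu(W)=0$, then $\|I_t(W)\|_{L^q}\le C(\sqrt{t\mathcal V}+K)$ for every $q\ge1$.
\item[(2)] Let $W$ depend on $t$. Suppose that $K$ and $t\mathcal V$ are bounded, $\bar G|W|(x_t)\to0$, and $t\mu((WG)^{m-1}W)\to c_m$ for all $m\ge1$. Then $I_t(W)$ converges, in law and with all moments, to the law with cumulants $m!\,c_m$.
\end{enumerate}
In particular, if $\mu(W)=0$, $K\to0$, $t\mathcal V$ is bounded and $2t\mu(WGW)\to v$, then the limit is $N(0,v)$.
\end{lem}

\begin{proof}
The Markov property gives Kac's formula
$$\frac{\E[I_t(W)^n]}{n!}=\int_{u_1+\dots+u_n\le t}\big(P^B_{u_1}W\cdots P^B_{u_n}W\big)(x_t)\,\d u.$$
Write $P_u^B=\mu+\tilde P_u$, expand the product, and integrate out the $k$ times attached to factors $\mu$. The right side becomes
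\begin{equation}\label{KAC}
\sum_{k=0}^n\ \sum_{n_0+\dots+n_k=n}\int1_{\{|u|\le t\}}\frac{(t-|u|)^k}{k!}\,a_{n_0}g_{n_1}\cdots g_{n_k}\,\d u.
\end{equation}
Here $n_0\ge0$, $n_1,\dots,n_k\ge1$, and $|u|$ is the sum of the remaining $n-k$ times. The factors depend on disjoint groups of these times: $a_0=1$ and
$$a_m=(\tilde P_{u_1}W\cdots\tilde P_{u_m}W)(x_t),\qquad g_m=\mu(W\tilde P_{u_1}W\cdots\tilde P_{u_{m-1}}W).$$
Even with the weight $\prod_i(1+u_i)$, the integral of $|a_m|$ is at most $K^{m-1}\bar G|W|(x_t)$ for $m\ge1$, and that of $|g_m|$ is at most $\mathcal VK^{m-2}$ for $m\ge2$.

If $g_1=\mu(W)=0$, every nonzero term of \eqref{KAC} is at most $(t\mathcal V)^kK^{n-2k}$ with $2k\le n$. Taking $n$ even proves (1).

In (2), the terms with $n_0\ge1$ tend to zero. In the other terms, replacing $1_{\{|u|\le t\}}(t-|u|)^k$ by $t^k$ changes it by at most $kt^{k-1}|u|$, which costs $O(1/t)$ thanks to the weight. So \eqref{KAC} converges to the coefficient of $z^n$ in $\exp(\sum_mc_mz^m)$. Since $|c_m|\le C^m$, these moments determine the law.
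\end{proof}

Apply (1) to centered functions. By \eqref{GB}, for $t\ge1$ and $0<r\le r'\le1$,
\begin{align}
\|\bm(h)\|_{L^q}&\le C\|h\|_{(r)}\big(\sqrt{\kappa(r)/t}+\kappa(r)/t\big),\label{M1}\\
\Big\|\int_r^{r'}\bm(h_\ell)\,\d\ell\Big\|_{L^q}&\le C\Lambda_t(r,r')\sup_{\ell\in[r,r']}\|h_\ell\|_{(\ell)},\label{M2}
\end{align}
where
$$\Lambda_t(r,r'):=\Big(\frac1t\int_r^{r'}\ell\kappa(\ell)\,\d\ell\Big)^{1/2}+\frac1t\int_r^{r'}\kappa(\ell)\,\d\ell.$$

\subsection{Smoothing and fluxes}

A vector field $j$ is a \emph{flux} of a signed measure $\nu$ if $\nu(\phi)=\mu(j\cdot\nn\phi)$ for all Lipschitz $\phi$. Then $\|\nu\|_{-1,p}\le\|j\|_p$. For $p>1$, the Hahn--Banach theorem gives a flux for which equality holds. Put
$$k_{\ell,y}(x):=2\ell\{\nn_yp_{\ell^2}(x,y)-p_{\ell^2}(x,y)Z(y)\}.$$
By the forward equation, $y\mapsto\int_r^{r'}\nu(k_{\ell,y})\d\ell$ is a flux of $\nu P_{r^2}-\nu P_{r'^2}$. If $\nu(M)=0$ we may take $r'=\infty$, by \eqref{H2}. For $\ell\le1$, \eqref{H1} gives $\|k_{\ell,y}\|_{(\ell)}\le C$ and $\int|k_{\ell,y}(x)|\mu(\d y)\le C$. Hence, by Schur's test,
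\begin{equation}\label{SCH}
\|g\mu-(g\mu)P_{r^2}\|_{-1,p}\le Cr\|g\|_p,\qquad r\le1.
\end{equation}

The modified empirical measure is $f_{t,r}\mu:=\mu_t^BP_{r^2}$, and
$$j_{t,r}(y):=\int_r^\infty\bm(k_{\ell,y})\,\d\ell$$
is a flux of $(f_{t,r}-1)\mu$. Use \eqref{M2} for $\ell\le1$, and \eqref{H2} and \eqref{M1} for $\ell\ge1$. Uniformly in $y$ and $r\le1$, we get
\begin{equation}\label{FJ}
\begin{split}
\|j_{t,r}(y)\|_{L^q}&\le C\big(t^{-1/2}+\Lambda_t(r,1)\big),\\
\|f_{t,r}(y)-1\|_{L^q}&\le C\big(\sqrt{\kappa(r)/t}+\kappa(r)/t\big).
\end{split}
\end{equation}
Moreover, \eqref{H1} shows that for every finite positive measure $\nu$,
\begin{equation}\label{SM}
\W_p(\nu,\nu P_{r^2})^p\le Cr^p\nu(M).
\end{equation}

\subsection{The Green operator at small scales}

We say that a family of functions $(h_r)$ has \emph{profile} $\psi\in C(\R^d)$ at $y\in O$ if $|h_r|\le Cr^{-d}\e^{-\rho(y,\cdot)/(Cr)}$ and $r^dh_r(\Phi_y(rz))\to\psi(z)$ locally uniformly as $r\to0$. In this case $\mu(h_r)\to\e^{V(y)}\int\psi$.

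\begin{lem}\label{L22}
Let $B\in\mathbf B(\alpha,1)$ and $\beta>0$, and let $(h_r)$ have profile $\psi$ at $y$. Then $r^\beta\bar G|h_r|$ is bounded, and it tends to zero uniformly outside any neighbourhood of $y$. Moreover, $r^\beta Gh_r(\Phi_y(rz))\to G_\alpha\psi(z)$ locally uniformly.

Consequently, if $(h'_r)$ has profile $\psi'$ at $y'$, then $r^\beta h'_rGh_r$ has at $y'$ the profile $\psi'G_\alpha\psi$ if $y'=y$, and the profile $0$ otherwise.
\end{lem}

\begin{proof}
Boundedness follows from \eqref{GB}. Let $U=\int_0^\infty\P(S_u^B\in\cdot)\d u$ and $\bar U=\int_0^\infty(1+u)\P(S_u^B\in\cdot)\d u$. Their Laplace transforms are $1/B$ and $1/B+1/B^2$, and
$$G=\int(P_s-\mu)\,U(\d s),\qquad\bar G=\int A_s\,\bar U(\d s).$$
Fix $T>1$ and let $Tr^2\le1$. For $s>Tr^2$ we have $\|A_s|h_r|\|_\infty\le C\sum_i\e^{-\lambda_i(Tr^2+s)}$. So this range contributes at most $Cr^\beta\kappa(\sqrt Tr)\le CT^{-\beta/2}$ to $r^\beta\bar G|h_r|$ and to $r^\beta|Gh_r|$.

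For $s\le Tr^2$, \eqref{H1} gives $r^dA_s|h_r|\to0$ uniformly away from $y$, while $r^{-2\alpha}\bar U([0,Tr^2])$ is bounded. Letting $T\to\infty$ proves the assertion on $\bar G$.

The measure $r^{-2\alpha}U(r^2\d s)$ has Laplace transform $r^{-2\alpha}/B(\lambda r^{-2})\to\lambda^{-\alpha}$. Hence it converges vaguely on $[0,\infty)$ to $s^{\alpha-1}\d s/\Gamma(\alpha)$, or to $\delta_0$ if $\alpha=0$. Also,
$$r^d\big((P_{r^2s}-\mu)h_r\big)(\Phi_y(rz))\to\e^{s\Delta}\psi(z)$$
uniformly in $s\in[0,T]$ and locally uniformly in $z$. This follows from \eqref{H3} for $s$ away from $0$, and from \eqref{H1} and the continuity of $\psi$ for $s$ near $0$. Integrate in $s$ and let $T\to\infty$.
\end{proof}

\section{Some lemmas}

The first bound in the next lemma is known, see \cite{Le}. The lemma and its proof also apply when $M$ is a Euclidean cube.

\begin{lem}\label{L31}
Let $f$ be a bounded probability density, and let $j$ be a flux of $(f-1)\mu$.
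\begin{enumerate}
\item[(1)] $\W_p(f\mu,\mu)\le p\|(f-1)\mu\|_{-1,p}$, with equality for $p=1$. For each $\vv>0$ there is a bounded continuous function $\Psi_\vv$ on $[0,\infty)$, with $\Psi_\vv(1)\le1+\vv$, such that $\W_p(f\mu,\mu)^p\le\mu(|j|^p\Psi_\vv(f))$.
\item[(2)] Let $0<\delta\le1\wedge(p-1)$, and let $[\,\cdot\,]_\delta$ be the H\"older seminorm. For $\phi\in C^2(M)$,
$$\mu(j\cdot\nn\phi)\le\|\nn\phi\|_{p'}\W_p(f\mu,\mu)+[\,|\nn\phi|\,]_\delta\,\W_p(f\mu,\mu)^{1+\delta}.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $p=1$ this is Kantorovich duality. Let $p>1$ and let $\phi$ be Lipschitz. The Hopf--Lax function $\phi_s=\inf_y\{\phi(y)+\rho(\cdot,y)^p/(ps^{p-1})\}$ is Lipschitz in $(s,x)$ and satisfies $\partial_s\phi_s\le-|\nn\phi_s|^{p'}/p'$ a.e., see \cite{AGS}. Let $\vartheta$ increase smoothly from $0$ to $1$ on $(0,1)$, and put $f_s=(1-\vartheta(s))f+\vartheta(s)$. By Young's inequality,
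$$\frac{\d}{\d s}\mu(f_s\phi_s)\le-\frac1{p'}\mu(f_s|\nn\phi_s|^{p'})-\vartheta'\mu(j\cdot\nn\phi_s)\le\frac1p\mu\big(\vartheta'^p|j|^pf_s^{1-p}\big).$$
Integrating in $s$ and using Kantorovich duality, we obtain
$$\W_p(f\mu,\mu)^p\le\mu\Big(|j|^p\int_0^1\vartheta'^pf_s^{1-p}\,\d s\Big).$$
We have $f_s\ge\vartheta$ and $f_s\ge f\wedge1$. The choice $\vartheta=s^p$ and an optimal flux give the first bound. For the second, take $\vartheta$ proportional to $s^p$ near $0$, with $\vartheta'^p\le1+\vv$. The inner integral is then at most $\Psi_\vv(f):=\min\{C_\vv,(1+\vv)(f\wedge1)^{1-p}\}$.

(2) Along a shortest path, $\phi(x)-\phi(y)\le|\nn\phi|(y)\rho(x,y)+[\,|\nn\phi|\,]_\delta\,\rho(x,y)^{1+\delta}$. Integrate against an optimal coupling whose $y$-marginal is $\mu$, and use H\"older's inequality.
\end{proof}

By \eqref{FJ}, \eqref{SM} and Lemma \ref{L31}(1), for all $r\le1$,
\begin{equation}\label{AP}
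\|\W_p(\mu_t^B,\mu)\|_{L^q}\le C\big(r+t^{-1/2}+\Lambda_t(r,1)\big).
\end{equation}

The next lemma is a form of sharp gradient truncation; compare \cite{Mu,AGGT}.

\begin{lem}\label{L32}
For each $\vv>0$ there is $p>1$ such that, for every $\nu$ with a flux $j\in L^2$,
$$\|\nu\|_{-1,p}\le(1+\vv)^2\|\nu\|_{-1,1}+\vv\|j\|_2.$$
\end{lem}

\begin{proof}
We first show that for $q$ large, all $\phi\in C^1(M)$ and all $x\ne y$,
\begin{equation}\label{MOR}
\phi(x)-\phi(y)\le(1+\vv)\rho(x,y)\Big(\frac1{\mu(\mathsf B)}\int_{\mathsf B}|\nn\phi|^q\d\mu\Big)^{1/q},
\end{equation}
where $\mathsf B$ is the ball with centre $x$ and radius $2\rho(x,y)$. Otherwise take counterexamples with $q_n\to\infty$. Rescale the metric and $\phi_n$ so that $\rho(x_n,y_n)=1$, $\phi_n(x_n)=0$ and the average equals $1$. Along a subsequence, the pointed manifolds converge smoothly to a dilate of $M$, to $\R^d$ or to a half-space. By Morrey's inequality, a further subsequence of $\phi_n$ converges locally uniformly in the open ball of radius $2$. The limit $\phi$ has averages of $|\nn\phi|^m$ at most $1$ for every $m$, so $|\nn\phi|\le1$. This contradicts $\phi(x)-\phi(y)\ge1+\vv$, because a shortest path from $x$ to $y$ stays in the ball.

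Now let $p'=q$ and $\|\nn\phi\|_q\le1$. The set $\Omega$ where the maximal function of $|\nn\phi|^q$ exceeds $(1+\vv)^q$ has measure at most $C(1+\vv)^{-q}$, with $C$ independent of $q$. The function $\tilde\phi=\inf_y\{\phi(y)+(1+\vv)^2\rho(\cdot,y)\}$ is $(1+\vv)^2$-Lipschitz, and by \eqref{MOR} it equals $\phi$ outside $\Omega$. Hence
$$\|\nn(\phi-\tilde\phi)\|_2\le\big(1+(1+\vv)^2\big)\mu(\Omega)^{1/4}\le\vv$$
for $q$ large. Write $\nu(\phi)=\nu(\tilde\phi)+\mu(j\cdot\nn(\phi-\tilde\phi))$, and use the density of $C^1(M)$ in $W^{1,q}$.
\end{proof}

\begin{lem}\label{L33}
Let $Y_t(y)$ be jointly measurable, with $\sup_{t,y}\|Y_t(y)\|_{L^3}<\infty$. Suppose that for a.e.\ $(y,y')$ the pair $(Y_t(y),Y_t(y'))$ converges in law to an independent pair with means $m(y),m(y')$. Then $\mu(Y_t)\to\mu(m)$ in $L^2(\P)$.
\end{lem}

\begin{proof}
By uniform integrability and dominated convergence, $\E\mu(Y_t)\to\mu(m)$ and $\E[\mu(Y_t)^2]\to\mu(m)^2$.
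\end{proof}

\section{Proof of Theorem \ref{T1}}

Since $\kappa$ is decreasing and $\int_0^1\ell\kappa(\ell)\d\ell<\infty$, we have $r^2\kappa(r)\to0$ and $r\int_r^1\kappa\to0$ as $r\to0$. So if $r=\delta_tt^{-1/2}$ and $\delta_t\to0$ slowly enough, then
$$\kappa(r)/t\to0,\qquad t^{-1/2}\int_r^1\kappa(\ell)\,\d\ell\to0.$$
Fix such an $r$. By \eqref{AP}, $\sqrt t\,\W_p(\mu_t^B,\mu)$ is bounded in every $L^q$. By \eqref{SM}, it therefore suffices to prove convergence in law of $\sqrt t\,\W_p(f_{t,r}\mu,\mu)$.

Lemma \ref{L21} with $W=t^{-1/2}(h-\mu(h))$ shows that $\sqrt t\,\bm(h)$ converges in law to $\Xi(h)$, jointly for finitely many bounded $h$. For fixed $\ell>0$ we have $j_{t,\ell}(y)=\bm(H_y)$, where $H_y(x)=\int_\ell^\infty(k_{s,y}(x)+2sZ(y))\d s$ is continuous in $(x,y)$. This kernel is a uniform limit of finite sums of products. By \eqref{M1} with $r=1$, it follows that $\sqrt t\,j_{t,\ell}$ converges in law in $L^q(\mu)$ to $j_\ell(y):=\Xi(H_y)$. Furthermore, \eqref{M2} gives
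$$\limsup_{t\to\infty}\sup_y\sqrt t\,\|j_{t,r}(y)-j_{t,\ell}(y)\|_{L^q}\le C\Big(\int_0^\ell s\kappa(s)\,\d s\Big)^{1/2},$$
and the same bound holds for $\|j_{\ell'}(y)-j_\ell(y)\|_{L^q}$ when $\ell'<\ell$. Thus $j_\ell$ has a limit $j_0$ in every $L^q(\P\times\mu)$ as $\ell\to0$, and $\sqrt t\,j_{t,r}\to j_0$ in law in $L^q(\mu)$. Since $\mu(j_\ell\cdot\nn\phi)=\Xi(P_{\ell^2}\phi)\to\Xi(\phi)$, the functional $\phi\mapsto\mu(j_0\cdot\nn\phi)$ is the required version of $\Xi$.

By \eqref{FJ} and Skorokhod's theorem, we may assume that almost surely $\sqrt t\,j_{t,r}\to j_0$ in $L^p(\mu)$ and $f_{t,r}\to1$ in $L^1(\mu)$. For $p=1$ the conclusion follows from $\W_1=\|\cdot\|_{-1,1}$. Let $p>1$, and choose a flux $D$ of the zero measure with $\|j_0+D\|_p=\|\Xi\|_{-1,p}$. Lemma \ref{L31}(1), applied to the flux $j_{t,r}+t^{-1/2}D$, gives
$$\limsup_{t\to\infty}\sqrt t\,\W_p(f_{t,r}\mu,\mu)\le\|\Xi\|_{-1,p}.$$
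For each smooth $\phi$, Lemma \ref{L31}(2) gives
$$\Xi(\phi)\le\|\nn\phi\|_{p'}\liminf_{t\to\infty}\sqrt t\,\W_p(f_{t,r}\mu,\mu).$$
Smooth functions are dense in $W^{1,p'}$, so the two bounds match.

Finally, $\|\Xi\|_{-1,2}^2=\sum_i\Xi(\phi_i)^2/\lambda_i$, and $G\phi_i=\phi_i/B(\lambda_i)$ when $Z=0$.\qed

\section{Proof of Theorem \ref{T2}}

Here $\beta=2$ and $\kappa(\ell)\le C\ell^{-2}$. Put
$$\sigma=\Big(\frac{\log t}t\Big)^{1/2},\qquad r=t^{-1/2}(\log t)^{1/4},\qquad f=f_{t,r},\qquad j=j_{t,r}.$$
Then $r=o(\sigma)$, $\kappa(r)/t\to0$ and $\Lambda_t(t^{-1/2},1)\le C\sigma$. By \eqref{AP}, $\sigma^{-1}\W_p(\mu_t^B,\mu)$ is bounded in every $L^q$. By \eqref{SM}, it suffices to prove that
\begin{equation}\label{AIM}
\sigma^{-p}\W_p(f\mu,\mu)^p\to \Upsilon_p:=\gamma_{d,p}\,w_d^{p/2}\mu(\e^{-pV/2})\quad\text{in probability.}
\end{equation}

\subsection{The martingale problem}

Below, $I$ denotes a compact interval in $(0,1)$, $\cW_I$ is the increment of $\cW$ over $I$, and $a$ is a homogeneous polynomial of even degree. An \emph{$I$-coefficient} is a random variable
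$$F=\mathsf F\big(\cW_{I_1}(a_1\theta_{i_1}),\dots,\cW_{I_n}(a_n\theta_{i_n})\big),\qquad \max I_1,\dots,\max I_n<\min I,$$
where $\mathsf F$ is smooth and bounded with all its derivatives. Let $\mathcal D_0$ and $\mathcal G_0$ be the sets of finite sums of terms
$$F\,\cW_I(a\theta_ke_i-a\theta_ie_k)\qquad\text{and}\qquad F\,\cW_I(a\theta),$$
respectively, where $F$ is an $I$-coefficient.

Step processes with such coefficients, whose values are odd polynomial fields, are dense among the predictable integrands in $L^q(\Omega;L^2([0,1];\mathbb H^d))$. On the sphere, an odd polynomial field $v$ splits as
$$v=(v\cdot\theta)\theta+\sum_{i<k}(v_i\theta_k-v_k\theta_i)(\theta_ke_i-\theta_ie_k),$$
and every even polynomial agrees with a homogeneous one. Hence, by the Burkholder--Davis--Gundy inequalities, for $1<q<\infty$ the set $\mathcal D_0$ is $L^q$-dense in $\mathcal D$. Likewise, $\mathcal G_0$ is $L^q$-dense among the martingale integrals in $L^q$ whose integrand is parallel to $\theta$.

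To see that $\gamma_{d,p}>0$, let $\Gamma$ be the martingale $\cW_\tau(\theta)$ stopped on leaving the unit ball. Then $\E|J+D|\ge\E[(J+D)\cdot\Gamma]=\E|\Gamma|^2>0$ for all $D\in\mathcal D$.

For $p>1$ we claim that
\begin{equation}\label{DU}
\gamma_{d,p}^{1/p}\le\sup_{\Gamma\in\mathcal G_0\setminus\{0\}}\frac{\E[J\cdot\Gamma]}{\|\Gamma\|_{L^{p'}}}.
\end{equation}
By the Hahn--Banach theorem, there is a functional $Y$ of $\cW$ with $\|Y\|_{L^{p'}}\le1$, $\E[Y\cdot J]=\gamma_{d,p}^{1/p}$, and $\E[Y\cdot D]=0$ for all $D\in\mathcal D$. These properties persist when $Y$ is replaced by $\frac12(Y(\cW)-Y(-\cW))$, so we may assume $\E Y=0$. By martingale representation, $Y=\int v\,\d\cW$. Orthogonality to $\mathcal D$ forces $v_\tau(\theta)$ to be parallel to $\theta$. Approximating $Y$ by elements of $\mathcal G_0$ proves \eqref{DU}.

\subsection{A central limit theorem across scales}

For a Schwartz function $\psi$ put $\tilde\psi(\theta)=\int_0^\infty\hat\psi(s\theta)\d s$, where $\hat\psi(\xi)=\int\e^{-\mathrm i\xi\cdot z}\psi(z)\d z$. Fix a nonzero radial $\eta\in C_c^\infty(\R^d)$ with $\hat\eta\ge0$. Let $\psi^a$ be the real multiple of $a(\partial)\eta$ for which $\int_0^\infty s\,\widehat{\psi^a}(s\theta)\d s=a(\theta)$ on the sphere. Put $I_t=\{t^{-\tau/2}:\tau\in I\}$ and
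$$u_{a,I}(y):=\int_{I_t}\ell\,\bm(\psi^a_{y,\ell})\,\d\ell,\qquad \mathsf n(y):=\frac{\e^{-V(y)/2}}{\sigma\sqrt{w_d}}.$$
For large $t$, $u_{a,I}$ is defined and smooth on any given compact subset of $O$. The $m$-th derivatives in $y$ of $\ell\psi^a_{y,\ell}$ have $\|\cdot\|_{(\ell)}$-norm at most $C\ell^{1-m}$. So by \eqref{M2}, uniformly on that subset,
\begin{equation}\label{UB}
\|\nn^mu_{a,I}(y)\|_{L^q}\le C\sigma\max_{\tau\in I}t^{(m-1)\tau/2},\qquad 0\le m\le3.
\end{equation}

\begin{lem}\label{L51}
For $y\in O$, jointly for finitely many $(a,I,i)$ and in law,
$$\mathsf n(y)E_iu_{a,I}(y)\to\cW_I(a\theta_i),\qquad \e^{V(y)}\mathsf n(y)j(y)\to J.$$
The convergence holds jointly at two distinct points, with independent limits.
\end{lem}

\begin{proof}
Apart from the range $\ell>1$ in $j$, which contributes $O(t^{-1/2})=o(\sigma)$, each component of $\nn u_{a,I}(y)$ and of $j(y)$ has the form $\bm(H)$ with $H=\int_{I_t}h_\ell\,\d\ell$. For $j$, the interval $I$ is $[0,1-o(1)]$. The family $(h_\ell)$ has a Schwartz profile $\psi$ at $y$. By \eqref{CH} and \eqref{H3}, this profile is
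\begin{equation}\label{PR}
\begin{aligned}
&\psi=-\partial_i\psi^a,&&\text{so }\tilde\psi=-\mathrm i\,a\theta_i,&&\text{for }E_iu_{a,I},\\
&\psi=-2\e^{-V(y)}\partial_i\mathsf g_1,&&\text{so }\tilde\psi=-\mathrm i\,\e^{-V(y)}\theta_i,&&\text{for the $i$-th component of }j.
\end{aligned}
\end{equation}
For $W=(H-\mu(H))/(t\sigma)$, \eqref{GB} gives $K\le C(\log t)^{-1/2}$ and $t\mathcal V\le C$. The same holds for linear combinations. By Lemma \ref{L21}, it remains to compute covariances.

Let $H'$ be a second such function, with data $I'$ and $\psi'$. Substituting $\ell=t^{-\tau/2}$ and $\ell'=\lambda\ell$, we find
$$\frac{\mu(HGH')}{\log t}=\frac12\int_I\d\tau\int_0^\infty1_{\{\lambda\ell\in I'_t\}}\,\ell^2\mu(h_\ell Gh'_{\lambda\ell})\,\d\lambda.$$
By \eqref{GB}, the integrand is bounded by $C(1\wedge\lambda^{-2})$. If the two base points differ, it tends to zero by Lemma \ref{L22}. If they coincide, Lemma \ref{L22} and Plancherel's formula give the limit
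$$\frac{|I\cap I'|\,\e^{V(y)}}{2(2\pi)^d}\int_0^\infty\d\lambda\int_{\R^d}\hat\psi(\xi)\overline{\hat\psi'(\lambda\xi)}\,|\xi|^{-2\alpha}\d\xi=\frac{|I\cap I'|\,\e^{V(y)}}{2(2\pi)^d}\int_{\mathbb S^{d-1}}\tilde\psi\,\overline{\tilde\psi'}\,\d\theta.$$
Here we used polar coordinates and $d-1-2\alpha=1$, and $\d\theta$ is the surface measure. The limiting covariance of $\bm(H)/\sigma$ and $\bm(H')/\sigma$ is the limit of $\mu(HGH'+H'GH)/\log t$. Inserting \eqref{PR} proves the lemma.
\end{proof}

For an $I$-coefficient $F$, define
$$F_t(y):=\mathsf F\big(\mathsf nE_{i_1}u_{a_1,I_1},\dots,\mathsf nE_{i_n}u_{a_n,I_n}\big)(y).$$
Let $\tau_0=\max_k\max I_k$, so that $\tau_0<\min I$. By \eqref{UB}, $\|\nn^mF_t(y)\|_{L^q}\le Ct^{m\tau_0/2}$ for $m\le2$. Thus $F_t$ varies on a much larger scale than $u_{a,I}$. Precisely, for every $\chi\in C_c^2(O)$, uniformly in $y$ and in every $L^q(\P)$,
\begin{equation}\label{COM}
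\begin{gathered}
\chi F_tu_{a,I}=o(\sigma),\qquad \nn(\chi F_tu_{a,I})=\chi F_t\nn u_{a,I}+o(\sigma),\\
\nn^2(\chi F_tu_{a,I})=O(\sigma t^{\max I/2}).
\end{gathered}
\end{equation}
In the next two subsections, $\chi\in C_c^\infty(O)$ satisfies $0\le\chi\le1$.

\subsection{Upper bound}

Let $D\in\mathcal D_0$. To each term $F\,\cW_I(a\theta_ke_i-a\theta_ie_k)$ of $D$ associate the function $s=\chi\e^{-V}F_tu_{a,I}$ and the vector field
$$\mathrm{div}_\mu(sE_k)E_i-\mathrm{div}_\mu(sE_i)E_k-s[E_i,E_k].$$
Integration by parts shows that this field is a flux of the zero measure. Let $D_t$ be the sum of these fields. Then $j+D_t$ is a flux of $(f-1)\mu$. By \eqref{COM} and Lemma \ref{L51},
$$\e^{V(y)}\mathsf n(y)(j+D_t)(y)\to J+\chi(y)D$$
in law, with independent limits at distinct points and with bounded moments. Lemma \ref{L33} now yields
$$\sigma^{-p}\mu(|j+D_t|^p)\to w_d^{p/2}\int_M\e^{-pV(y)/2}\,\E|J+\chi(y)D|^p\,\mu(\d y)\quad\text{in probability.}$$
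By \eqref{FJ}, $\Psi_\vv(f)\to\Psi_\vv(1)$ in $L^2(\P\times\mu)$. So by the Cauchy--Schwarz inequality, inserting the weight $\Psi_\vv(f)$ multiplies the limit by $\Psi_\vv(1)\le1+\vv$. Apply Lemma \ref{L31}(1), let $\vv\to0$ and $\chi\uparrow1_O$, and minimize over $D$. This proves the upper bound in \eqref{AIM}.

\subsection{Lower bound}

Let $p>1$, and let $\Gamma=\sum F\,\cW_I(a\theta)$ be a nonzero element of $\mathcal G_0$. Put
$$\varphi_t:=\chi\,\e^{-(p-1)V/2}\,\mathsf n\sum F_tu_{a,I}.$$
By \eqref{COM} and Lemma \ref{L51}, $\nn\varphi_t(y)$ converges in law to $\chi(y)\e^{-(p-1)V(y)/2}\Gamma$, jointly with $\e^{V(y)}\mathsf n(y)j(y)\to J$. Hence, by Lemma \ref{L33}, in probability
\begin{equation}\label{LOW}
\begin{split}
\sigma^{-1}\mu(j\cdot\nn\varphi_t)&\to\sqrt{w_d}\;\E[J\cdot\Gamma]\,\mu(\chi\e^{-pV/2}),\\
\|\nn\varphi_t\|_{p'}^{p'}&\to\E|\Gamma|^{p'}\mu(\chi^{p'}\e^{-pV/2}).
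\end{split}
\end{equation}
Let $\tau_1<1$ be the largest endpoint of the intervals in $\Gamma$. By \eqref{COM}, for every $q$ the norms $\|\nn\varphi_t\|_q$ and $t^{-\tau_1/2}\|\nn^2\varphi_t\|_q$ are bounded in probability. Take $\delta=\frac12\wedge(p-1)$, and take $q$ so large that $\delta_1:=\delta+d/q$ satisfies $\delta_1<1$ and $\delta_1\tau_1<\delta$. The Gagliardo--Nirenberg inequality
$$[g]_\delta\le C\|g\|_q^{1-\delta_1}\big(\|g\|_q+\|\nn g\|_q\big)^{\delta_1},$$
applied to $g=|\nn\varphi_t|$, shows that $\sigma^\delta[\,|\nn\varphi_t|\,]_\delta\to0$ in probability. So the last term in Lemma \ref{L31}(2) is $o(\sigma)$ in probability. Combine that lemma with \eqref{LOW}, let $\chi\uparrow1_O$, and use \eqref{DU}. This proves the lower bound in \eqref{AIM} for $p>1$.

For every $p>1$, \eqref{LOW} and \eqref{DU} also show that $\sigma^{-1}\|(f-1)\mu\|_{-1,p}$ is asymptotically at least $\Upsilon_p^{1/p}$ in probability. By Jensen's inequality, $\Upsilon_p^{1/p}\ge\Upsilon_1$. Since $\sigma^{-1}\|j\|_2$ is bounded in $L^2(\P)$, Lemma \ref{L32} with $\vv\to0$ gives the lower bound for $p=1$.\qed

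\section{Proof of Theorem \ref{T3}}

Now $\beta>2$. For $N\ge1$ and $\ell=Nt^{-1/\beta}\le1$,
\begin{equation}\label{SUP}
\kappa(\ell)/t\le CN^{-\beta},\qquad\Lambda_t(\ell,1)\le Ct^{-1/\beta}N^{1-\beta/2},\qquad t^{-1/2}=o(t^{-1/\beta}).
\end{equation}
By \eqref{AP}, $Y_t:=t^{p/\beta}\W_p(\mu_t^B,\mu)^p$ is bounded in every $L^q$. Put $c=c_{d,\alpha,p}$ and $c_*=c\,\mu(\e^{-pV/\beta})$. We shall prove that
\begin{equation}\label{TWO}
\liminf_{t\to\infty}\E Y_t\ge c_*,\qquad \P(Y_t>c_*+\vv)\to0\quad\text{for all }\vv>0.
\end{equation}
The first assertion implies $c<\infty$. The second gives $\E(Y_t-c_*)^+\to0$. Together they give $\E|Y_t-c_*|\to0$, and hence convergence in every $L^q$.

\subsection{The local limit}

For $y\in O$ put $r_y=(t\e^{V(y)})^{-1/\beta}$, and define the rescaled measure $\omega_t^y$ on $\R^d$ by
$$\omega_t^y(h):=\e^{-V(y)}\mu_t^B(h_{y,r_y}),\qquad h\in C_c(\R^d).$$
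Here $\mu_t^B$ is restricted to a small normal ball around $y$. Spaces of measures carry the vague topology. By \eqref{M1}, $\omega_t^y(h)$ has bounded moments, locally uniformly in $y$.

\begin{lem}\label{L61}
The law $\PP$ exists. For distinct $y,y'\in O\setminus\{x_\infty\}$, the pair $(\omega_t^y,\omega_t^{y'})$ converges in law to $\PP\otimes\PP$. The law $\PP$ is stationary with unit intensity, ergodic, and invariant under $z\mapsto-z$. Moreover, for $q\ge1$, $\ell\ge1$ and every compactly supported measurable $h$ with $\int|h|\le1$ and $|h|\le\ell^{-d}$,
\begin{equation}\label{FL}
\Big\|\omega(h)-\int h\Big\|_{L^q(\PP)}\le C\ell^{-\beta/2}.
\end{equation}
Finally, $c>0$.
\end{lem}

\begin{proof}
We have $\omega_t^y(h)=I_t(W)$ with $W=r_y^\beta h_{y,r_y}$. By \eqref{GB}, $K$ and $t\mathcal V$ are bounded. Lemma \ref{L22} gives $\bar G|W|(x_t)\to0$ and, by iteration,
$$t\mu((WG)^{m-1}W)\to\int(hG_\alpha)^{m-1}h\,\d z.$$
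For the sum of two such functions based at $y\ne y'$, the mixed terms tend to zero by the same lemma. Now apply Lemma \ref{L21}(2). Convergence in law of the integrals of all $h\in C_c$ implies convergence in law to a random measure \cite{Ka}.

The invariance properties and the intensity are read from \eqref{CUM}. For $h+h'(\cdot-z)$, the mixed terms in \eqref{CUM} vanish as $|z|\to\infty$, so $\PP$ is mixing. For continuous $h$ as in \eqref{FL} we have $\|G_\alpha|h|\|_\infty\le C\ell^{-\beta}$. So for $m\ge2$ the $m$-th cumulant is at most $C_m\ell^{-\beta(m-1)}\le C_m\ell^{-m\beta/2}$ in absolute value. This gives \eqref{FL}, which extends to measurable $h$ by approximation in $L^1$.

If $c=0$, there are shift couplings with $\zeta\to0$ in probability, so $\PP^0=\PP$. Then \eqref{PALM} gives $\EE[F(\omega)\omega(h)]=\EE[F(\omega)]\int h$ for all bounded $F$, so $\omega(h)$ is deterministic. This is impossible, since its variance is $2\int hG_\alpha h>0$ for $h\ne0$.
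\end{proof}

\subsection{Lower bound}

We use a deterministic consequence of \eqref{CH} and the continuity of $V$:
\begin{equation}\label{SH}
\begin{gathered}
\text{if }y_t\to y\in O,\ z_t\to z\text{ and }\omega_t^{y_t}\to\omega,\\
\text{then }\omega_t^{w_t}\to\Theta_z\omega\text{ for }w_t=\Phi_{y_t}(r_{y_t}z_t).
\end{gathered}
\end{equation}

We first identify the local limit around a point sampled from $\mu_t^B$. Let $\varphi\in C_c(O)$, let $F$ be bounded and continuous, and let $h\in C_c(\R^d)$ be a probability density. By \eqref{CH}, $\int\e^{-V(y)}h_{y,r_y}(x)\mu(\d y)\to1$ uniformly for $x$ in the support of $\varphi$. Insert this factor, and write $w=\Phi_y(r_yz)$. We obtain
\begin{equation}\label{PL}
\begin{split}
\E\int\varphi(x)F(\omega_t^x)\,\mu_t^B(\d x)&=\int\mu(\d y)\,\E\int h(z)\varphi(w)F(\omega_t^w)\,\omega_t^y(\d z)+o(1)\\
&\to\mu(\varphi)\,\EE\int h(z)F(\Theta_z\omega)\,\omega(\d z)=\mu(\varphi)\,\EE^0F.
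\end{split}
\end{equation}
The convergence follows from Lemma \ref{L61}, \eqref{SH} and the moment bounds.

Given the path, sample $(x,y)$ from a measurably chosen optimal coupling of $\mu_t^B$ and $\mu$. Then $y$ has law $\mu$ and is independent of the path. Put $\zeta_t=\Phi_y^{-1}(x)/r_y$ when $x$ lies in the normal ball around $y$, and $\zeta_t=0$ otherwise. The first case has probability tending to one, and
$$\E Y_t\ge\E\big[\e^{-pV(y)/\beta}|\zeta_t|^p\big].$$
In particular $\zeta_t$ is tight. Take a subsequence along which $\E Y_t$ tends to its lower limit and $(y,\omega_t^y,\zeta_t)$ converges in law to some $(y,\omega,\zeta)$. By Lemma \ref{L61}, $(y,\omega)$ has law $\mu\otimes\PP$. By \eqref{SH} and \eqref{PL}, $(y,\Theta_\zeta\omega)$ has law $\mu\otimes\PP^0$. Thus, conditionally on $y$, the pair $(\omega,\zeta)$ is a shift coupling, and $\E[|\zeta|^p\,|\,y]\ge c$ almost surely. Fatou's lemma gives the first assertion of \eqref{TWO}.

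\subsection{From shift couplings to cubes}

Let $Q_N=(-N/2,N/2)^d$. Let $\cC_N(\omega)$ be the optimal cost, for $|x-y|^p$, of transporting $\omega|_{Q_N}$ to the uniform measure on $Q_N$ with the same mass. The idea of the next proof is that a symmetrized shift coupling carries no mean flux, so it can be cut off at the boundary of a large cube at negligible cost.

\begin{prp}\label{P62}
Let $\PP$ be the law of a stationary ergodic random measure of unit intensity, invariant under $z\mapsto-z$, which satisfies \eqref{FL} for some $\beta>2$. Then every shift coupling $(\omega,\zeta)$ satisfies
$$\limsup_{N=2^n\to\infty}N^{-d}\,\EE\,\cC_N\le\E|\zeta|^p.$$
\end{prp}

\begin{proof}
We may assume $\E|\zeta|^p<\infty$. The reflection of a shift coupling is again a shift coupling. Mixing the two with equal weights, we may assume $\E\zeta=0$. Let $\mathsf q(\omega,\d z)$ be the conditional law of $\zeta$ given $\omega$. Let $\Pi$ be the image of $\mathsf q(\Theta_y\omega,\d z)\,\d y$ under $(y,z)\mapsto(y+z,y)$. Its second marginal is Lebesgue measure. Its first marginal $\Pi_1$ equals $\omega$ almost surely, because for $F,h\ge0$,
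\begin{align*}
\EE[F(\omega)\Pi_1(h)]&=\int\E[F(\Theta_{-y}\omega)h(y+\zeta)]\,\d y=\int h(x)\,\E F(\Theta_{-x}\Theta_\zeta\omega)\,\d x\\
&=\int h(x)\,\EE^0F(\Theta_{-x}\omega)\,\d x=\EE[F(\omega)\omega(h)].
\end{align*}

(a) \emph{Cut-off.} Let $R$ and $N\ge8R$ be powers of $2$, and write $Q=Q_N$. In this proof $\omega$ is restricted to $Q$ when it is transported, spatial norms refer to Lebesgue measure, and $C$ is independent of $R$ and $N$. Let $\pi$ be the restriction of $\Pi$ to $\{x,y\in Q,\ |x-y|\le R\}$, with marginals $\pi_1,\pi_2$. The remainders $\omega'=\omega|_Q-\pi_1$ and $\lambda'=1_Q-\pi_2$ are positive, and $\lambda'$ has density at most $1$. Both have expected mass $mN^d$, where
$$m\le\P(|\zeta|>R)+2dR/N.$$

Let $\eta$ be a smooth radial probability density supported in the unit ball, and $\eta_R=R^{-d}\eta(\cdot/R)$. For a function $\phi$ on $Q$, let $\bar\phi$ be its extension to $\R^d$ by repeated reflection in the faces, and put $T\phi=\bar\phi*\eta_R$. This is a symmetric Markov operator on $Q$. Its kernel is at most $CR^{-d}$ and vanishes when $|x-y|>R$. Also $\|\phi-T\phi\|_{p'}\le CR\|\nn\phi\|_{p'}$.

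Put $\nu=\pi_2+\omega'T$ and $k=N^{-d}\omega(Q)$. Using $\pi$, and moving $\omega'$ by $T$, we get
\begin{equation}\label{C1}
\EE\,\W_p(\omega|_Q,\nu)^p\le N^d\big(\E|\zeta|^p+mR^p\big).
\end{equation}
By \eqref{FL}, $\PP(k<\frac12)$ decays faster than any power of $N$. On that event $\cC_N\le CN^{d+p}$, so it can be ignored. On $\{k\ge\frac12\}$, Lemma \ref{L31}(1) gives $\W_p(\nu,k)\le2p\|\nu-k\|_{-1,p}$. We estimate separately the three terms of
\begin{equation}\label{DEC}
\nu-k=(\omega|_QT-k)+(\lambda'T-\lambda')-(\pi_1-\pi_2)T.
\end{equation}

(b) \emph{The first two terms.} Let $g$ be the density of $\omega|_QT$, and let $g^{(\ell)}$ be its average over the dyadic subcubes of side $\ell$, so that $g^{(N)}=k$. By \eqref{FL}, at every point of $Q$,
$$\|g-1\|_{L^p(\PP)}\le CR^{-\beta/2},\qquad\|g^{(\ell)}-1\|_{L^p(\PP)}\le C\ell^{-\beta/2}.$$
Write $g-k=(g-g^{(R)})+\sum_{R\le\ell<N}(g^{(\ell)}-g^{(2\ell)})$, and apply the Poincar\'e inequality on the subcubes. Since $\beta>2$,
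\begin{equation}\label{C2}
\big(\EE\|g-k\|_{-1,p}^p\big)^{1/p}\le CN^{d/p}\sum_{\ell\ge R\text{ dyadic}}\ell^{1-\beta/2}\le CN^{d/p}R^{1-\beta/2}.
\end{equation}
For the second term, $0\le\lambda'\le1$ gives
\begin{equation}\label{C3}
\EE\|\lambda'T-\lambda'\|_{-1,p}^p\le CR^p\,\EE\|\lambda'\|_p^p\le CN^dmR^p.
\end{equation}

(c) \emph{The third term.} We have $(\pi_1-\pi_2)(T\phi)=\int_{\R^d}\mathsf v\cdot\nn\bar\phi$, where
$$\mathsf v(w):=\int(x-y)\int_0^1\eta_R\big(y+s(x-y)-w\big)\,\d s\,\pi(\d x,\d y).$$
This field is supported in the closure of $Q_{N+2R}$, so $\|(\pi_1-\pi_2)T\|_{-1,p}\le C\|\mathsf v\|_{L^p(\R^d)}$. Since $\pi_2\le1$, we have $|\mathsf v|\le CR$. For $w\in Q_{N-4R}$, the restriction to $Q$ has no effect on $\mathsf v(w)$. By stationarity, $\mathsf v(w)$ then has the law of
$$\mathsf v_R:=\int\d y\int_{|z|\le R}z\int_0^1\eta_R(y+sz)\,\d s\,\mathsf q(\Theta_y\omega,\d z).$$
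Consequently,
\begin{equation}\label{C4}
\limsup_{N\to\infty}N^{-d}\,\EE\|(\pi_1-\pi_2)T\|_{-1,p}^p\le C\,\EE|\mathsf v_R|^p.
\end{equation}
Let $\bar\zeta(\omega)=\int z\,\mathsf q(\omega,\d z)$. Since
$$\Big|1_{\{|z|\le R\}}\int_0^1\eta_R(y+sz)\,\d s-\eta_R(y)\Big|\le CR^{-d}1_{\{|y|\le2R\}}\Big(1\wedge\frac{|z|}R\Big),$$
Minkowski's and Jensen's inequalities give
$$\|\mathsf v_R\|_{L^p(\PP)}\le\Big\|\int\eta_R(y)\bar\zeta(\Theta_y\omega)\,\d y\Big\|_{L^p(\PP)}+C\Big(\E\Big[|\zeta|^p\Big(1\wedge\frac{|\zeta|}R\Big)^p\Big]\Big)^{1/p}.$$
As $R\to\infty$, the first term tends to $|\E\zeta|=0$ by the mean ergodic theorem, and the second tends to zero by dominated convergence.

Finally, combine \eqref{C1}--\eqref{C4} by the triangle inequality. Let $N\to\infty$ and then $R\to\infty$, noting that $R^p\P(|\zeta|>R)\to0$.
\end{proof}

\subsection{Upper bound}

Fix $N=2^n$ and $\chi\in C_c(O)$ with $0\le\chi<1$. Below, $t$ is large and $C$ is independent of $N$ and $\chi$. Put
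$$\ell=Nt^{-1/\beta},\quad Q^y=\Phi_y(r_yQ_N),\quad \mathsf m(\d y)=\frac{\chi(y)\mu(\d y)}{\mu(Q^y)},\quad\vartheta(x)=\mathsf m(\{y:x\in Q^y\}).$$
By \eqref{CH}, $\vartheta\to\chi$ uniformly, so $\vartheta\le1$. Define a Markov kernel on $M$ by
$$T(x,\cdot):=\int1_{Q^y}(x)\,\mu(\cdot\,|\,Q^y)\,\mathsf m(\d y)+(1-\vartheta(x))P_{\ell^2}(x,\cdot).$$
It has a density $T(x,w)\le C\ell^{-d}$ with respect to $\mu$. Moreover,
\begin{equation}\label{MT}
\mu T=\vartheta\mu+((1-\vartheta)\mu)P_{\ell^2}\le2\mu.
\end{equation}

We first bound $\W_p(\mu_t^B,\mu_t^BT)$. Decompose $\mu_t^B=\int\mu_t^B|_{Q^y}\,\mathsf m(\d y)+(1-\vartheta)\mu_t^B$. Transport each piece $\mu_t^B|_{Q^y}$ optimally to the corresponding multiple of $\mu|_{Q^y}$, and use \eqref{SM} for the last piece. In the coordinates $z\mapsto\Phi_y(r_yz)$ on $Q_N$, the distance $\rho/r_y$ and the measure $\mu(\cdot\,|\,Q^y)$ are Euclidean and uniform up to factors $1+o(1)$. Therefore
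\begin{align*}
t^{p/\beta}\W_p(\mu_t^B,\mu_t^BT)^p\le{}&\int\chi(y)\e^{-pV(y)/\beta}\big\{N^{-d}\cC_N(\omega_t^y)+o(1)\,\omega_t^y(Q_N)\big\}\mu(\d y)\\
&+CN^p\mu_t^B(1-\vartheta).
\end{align*}
The functional $\cC_N$ is at most $CN^p\omega(Q_N)$. It is continuous at every $\omega$ with $\omega(\partial Q_N)=0$, hence $\PP$-almost everywhere. By Lemmas \ref{L61} and \ref{L33}, the right side converges in probability to
\begin{equation}\label{U1}
N^{-d}\,\EE[\cC_N]\,\mu(\chi\e^{-pV/\beta})+CN^p\mu(1-\chi).
\end{equation}

Next we bound $\W_p(\mu_t^BT,\mu)$. Let $g(w)=\bm(T(\cdot,w))$ be the density of $\bm T$. By Lemma \ref{L31}(1), \eqref{MT} and \eqref{SCH},
$$\W_p(\mu_t^BT,\mu)\le C\ell\|1-\vartheta\|_p+C\ell\|g\|_p+p\|(g\mu)P_{\ell^2}\|_{-1,p}.$$
Since $\|T(\cdot,w)\|_{(\ell)}\le C$, \eqref{M1} and \eqref{SUP} give $\E\|g\|_p\le CN^{-\beta/2}$. The measure $(g\mu)P_{\ell^2}$ has the flux $y\mapsto\int_\ell^\infty\bm(Tk_{s,y})\,\d s$. The operator $T$ preserves constants, and $\|Th\|_{(s)}\le2\|h\|_{(s)}$ by \eqref{MT}. So this flux obeys the bound \eqref{FJ} for $j_{t,\ell}$. By \eqref{SUP}, we conclude that
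\begin{equation}\label{U2}
\limsup_{t\to\infty}t^{1/\beta}\,\E\,\W_p(\mu_t^BT,\mu)\le CN\|1-\chi\|_p+CN^{1-\beta/2}.
\end{equation}

Combine \eqref{U1} and \eqref{U2} by the triangle inequality and Markov's inequality. Let $\chi\uparrow1_O$, and then let $N\to\infty$ using Proposition \ref{P62}. This proves the second assertion of \eqref{TWO}, and with it Theorem \ref{T3}.\qed

\medskip
Comparing \eqref{U1} and \eqref{U2} with the lower bound shows also that $c_{d,\alpha,p}=\lim_{n}2^{-nd}\,\EE\,\cC_{2^n}$. For $\alpha=1$ this is the interlacement constant of \cite{MT}, up to the normalization of Brownian motion.

\subsection{A consequence for random matching}

Let $\omega$ be a Poisson process of unit intensity on $\R^d$, $d\ge3$, and let $p\ge1$. Following \cite{HW}, let $\overline c(p,d)=\lim_NN^{-d}\,\EE\,\cC_N$. Let $\underline c(p,d)\le\overline c(p,d)$ be the corresponding limit when mass may be exchanged with $\partial Q_N$. By \cite[Theorem 1.2]{HW}, $\underline c(p,d)$ is the infimum of the cost per unit volume over equivariant couplings of $\omega$ and Lebesgue measure. The following was known for $p=2$; see the discussion in \cite{HW}.

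\begin{cor}\label{C63}
$\underline c(p,d)=\overline c(p,d)$ for all $p\ge1$ and $d\ge3$.
\end{cor}

\begin{proof}
The $m$-th cumulant of $\omega(h)$ is $\int h^m$, so \eqref{FL} holds with $\beta=d>2$. Given an equivariant coupling $\Pi$, consider the law
$$A\mapsto\EE\int_{\R^d\times[0,1]^d}1_A(\Theta_y\omega,x-y)\,\Pi(\d x,\d y).$$
By the mass transport principle it is the law of a shift coupling \cite{LT}, and its $\E|\zeta|^p$ is the cost of $\Pi$ per unit volume. Proposition \ref{P62} therefore gives $\overline c(p,d)\le\underline c(p,d)$.
\end{proof}

\end{document}
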